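\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[breaklinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\poly}{\mathrm{poly}}
\newcommand{\F}{\mathbb{F}_2}
\newcommand{\Goal}{\mathrm{Goal}}

\title{Superlinear Lower Bounds Without ETH:\\
Weisfeiler--Leman Equivalence Requires Time $n^{k-1-o(1)}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove unconditional superlinear lower bounds for a classical family of polynomial time problems.
For every fixed $k\ge 3$, a deterministic word RAM needs $n^{k-1}/(\log n)^{O(1)}$ steps to decide whether two $n$-vertex graphs are equivalent under the $k$-dimensional Weisfeiler--Leman algorithm, even if the graphs have $O(n\log n)$ edges.
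The problem is decidable in $O(n^{k+1}\log n)$ time, and the previous lower bound was $n^{\Omega(k)}$ for sufficiently large $k$.
The same construction shows that the algorithm can need $\Omega(n^{k-1}/(\log n)^{2k-2})$ refinement rounds.
This improves the bound $\Omega(n^{k/2})$ and matches the upper bound $O(n^{k-1}\log n)$ up to logarithmic factors, which determines the exponent of the iteration number in every dimension.
\end{abstract}

\section{Introduction}
\subsection{Motivation}

The time hierarchy theorem provides polynomial time problems of every degree of difficulty, but these problems are made for the purpose. It is much harder to prove a superlinear lower bound for a problem that is studied for its own sake.

Salamon and Wehar~\cite{SW22} approached this goal by weakening the hypotheses used in conditional lower bounds. They showed that the exponential time hypothesis (ETH) rules out essentially-linear time Turing machines for log-CircuitSAT, the satisfiability problem for circuits with logarithmically many inputs. Williams~\cite{Wil24} developed this kind of speed-up argument further. Two recent preprints refute ETH~\cite{ETH1,ETH2}, which gives us more reason to pursue the original goal directly. Ideally, we would like a lower bound that needs no hypothesis, holds for random access machines, and has an exponent close to that of the known algorithms.

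We obtain such bounds for Weisfeiler--Leman equivalence. The $k$-dimensional Weisfeiler--Leman algorithm ($k$-WL) is the standard combinatorial test for graph isomorphism. It is an ingredient of Babai's isomorphism algorithm~\cite{Bab16} and the usual measure of the expressive power of graph neural networks~\cite{Mor19}. Two graphs pass the test exactly when they satisfy the same sentences of $(k+1)$-variable logic with counting~\cite{CFI92}. They also pass it exactly when they receive equally many homomorphisms from every graph of treewidth at most $k$~\cite{Dvo10,DGR18}. We ask how fast any algorithm can decide this equivalence, whether or not it works by refining colours.

\subsection{Our Contribution}

Our main result, Theorem~\ref{thm:time} with Corollary~\ref{cor:time}, is that for every fixed $k\ge3$, deciding $k$-WL equivalence takes $n^{k-1}/(\log n)^{O(1)}$ steps on a deterministic word RAM. The hard graphs are simple, uncoloured and have $O(n\log n)$ edges. The bound is therefore $N^{k-1-o(1)}$ in terms of the input length $N$, and it is nearly quadratic already for $k=3$. Since $O(n^{k+1}\log n)$ steps suffice~\cite{IL90}, the optimal exponent lies between $k-1$ and $k+1$. The closest earlier result is an unconditional $n^{\Omega(k)}$ bound for sufficiently large $k$~\cite{OAI26}.

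Our second result, Theorem~\ref{thm:rounds}, concerns the algorithm itself. We construct $n$-vertex graphs on which $k$-WL needs $\Omega(n^{k-1}/(\log n)^{2k-2})$ rounds. The best earlier lower bound that we know of is $\Omega(n^{k/2})$~\cite{GLNS23}, and the upper bound is $O(n^{k-1}\log n)$~\cite{GLN23}. Thus the worst-case number of rounds is $n^{k-1\pm o(1)}$ for every fixed $k\ge2$.

Both results tolerate a gap in the dimension. For $1\le c\le k-1$, there are graphs that $k$-WL distinguishes, but for which even $(k+c-1)$-WL needs $n^{k-c-o(1)}$ rounds. The earlier exponent was $k/(c+1)$~\cite{RFJNP25}. For $c\le k-2$, it takes $n^{k-c-o(1)}$ time to separate pairs that $k$-WL distinguishes from pairs that $(k+c-1)$-WL does not.

As in~\cite{SW22}, the method is to make a small instance stand for a long computation while keeping track of the constant in front of a logarithmic number of bits. Section~\ref{sec:register} expresses $T$ steps of a RAM as a derivation over a register of $(1+o(1))\log T$ bits. This part adapts known circuit constructions. Section~\ref{sec:pebbles} contains the main new construction, which lets $k$ pebbles on an $n$-vertex graph carry a register of $(k-1-o(1))\log n$ bits. The register is stored as a word of an error-correcting code, one symbol per pebble. The parity checks of the code are enforced one bit at a time along long wires, so that no vertex has to record two symbols.

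Our time bounds concern deterministic algorithms. We do not prove a lower bound for log-CircuitSAT itself.

\section{Background}

Logarithms have base 2, and constants in asymptotic notation may depend on $k$. We identify $p\in\{0,1\}^m$ with the integer $\sum_{j<m}p_j2^j$. We write $\oplus$ for bitwise addition and $e_j$ for the string whose only nonzero bit is bit $j$.

\subsection{Unconditional Lower Bounds}

Unconditional polynomial lower bounds for decision problems on general machines are usually derived from diagonalization~\cite{HS65,CR73}. Examples include pebble games~\cite{AIK84}, intersection problems for automata~\cite{SW15}, and $k$-consistency~\cite{Ber13}. These results reflect the correspondence between deterministic time and alternating space~\cite{CKS81}, and they lose a constant factor in the exponent. Balasubramanian and Majumdar~\cite{BM26} avoided this loss for multitape Turing machines and proved that pushdown reachability requires $N^{2-o(1)}$ time on them.

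\subsection{Random Access Machines}

A \emph{RAM} with word length $w$ has a read-only input, finitely many registers, and $2^w$ memory words that are initially zero. An instruction accesses at most one memory word. We fix any finite instruction set that contains the usual arithmetic, Boolean, branching and indirect addressing instructions, and whose operations are computable in $\poly(w)$ time. An algorithm for a graph problem has word length $a\lceil\log n\rceil$ for some constant $a$ and receives adjacency lists. All machines are deterministic. Lower bounds for this model also apply to multitape Turing machines.

\subsection{The Weisfeiler--Leman Algorithm}

Let $k\ge2$. The algorithm $k$-WL initially colours each $k$-tuple of vertices by its pattern of equalities and adjacencies. One round replaces a colouring $\chi$ with the colouring that gives a tuple $v$ the pair consisting of $\chi(v)$ and the multiset
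\[
 \{\!\{\,(\chi(v[1/u]),\dots,\chi(v[k/u])) \mid u\text{ a vertex}\,\}\!\},
\]
where $v[i/u]$ is $v$ with its $i$th entry replaced by $u$. Two graphs are \emph{distinguished} after $\rho$ rounds if their multisets of colours then differ. They are \emph{$k$-WL equivalent} if this never happens. The \emph{iteration number} of a graph is the number of rounds that strictly refine its partition into colour classes.

Grohe~\cite{Gro99} used one-way gadgets to prove that the equivalence problem is $\mathsf P$-complete. F\"urer~\cite{Fur01} proved a linear lower bound on the iteration number by applying the construction of Cai, F\"urer and Immerman~\cite{CFI92} to long grids. Berkholz and Nordstr\"om~\cite{BN23} compressed systems of parity equations to obtain $n^{\Omega(k/\log k)}$ for relational structures, and this was raised to $n^{\Omega(k)}$ in~\cite{GLN23}. The bounds for graphs in~\cite{GLNS23,RFJNP25} come from folding the rows of a cylindrical grid with different periods. Our construction also uses parity equations, a compressed grid, and a tight supply of pebbles. It replaces the periodic folding with a code.

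\subsection{Pebble Games}

The \emph{$K$-pebble game} is played by Spoiler and Duplicator on two graphs of equal order, possibly with vertex colours. There are $K$ pairs of pebbles, initially off the graphs. In a move, Spoiler picks up a pair and puts one of its pebbles on a vertex of either graph. Duplicator puts the other pebble on the other graph. Spoiler wins as soon as the pebbled pairs fail to define a partial isomorphism.

In the \emph{bijective} game, Duplicator announces a bijection between the vertex sets after Spoiler has picked up a pair. Spoiler then puts the pair on a vertex and its image. If Spoiler wins the ordinary game, then he also wins the bijective game.

\begin{theorem}[\cite{Imm82,CFI92,Hel96}]\label{thm:games}
Consider two finite graphs of equal order.
\begin{enumerate}
\item Spoiler wins the $K$-pebble game if and only if a first-order sentence with $K$ variables distinguishes the graphs. This also holds for coloured graphs.
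\item For $k\ge2$, Spoiler wins the bijective $(k+1)$-pebble game if and only if $k$-WL distinguishes the graphs. If it does so after $\rho$ rounds, then he can win within $\rho+k$ moves.
\end{enumerate}
\end{theorem}

\section{Packing Time into a Register}\label{sec:register}

In this section we express a RAM computation by a short list of inference rules acting on one register. The rules resemble the relation programs of~\cite{BM26}. The treatment of memory follows the simulations of RAMs by cyclic circuits due to Heath, Kolesnikov and Ostrovsky~\cite{HKO23} and Heath~\cite{Hea23}, which combine cells that are read only once with a network that routes requests as they arrive. We need a very regular form of that simulation, so we give a full proof.

\subsection{Horn Programs}

\begin{definition}
A \emph{Horn program of width $m$} has finitely many predicates on $\{0,1\}^m$, one of which is called $\Goal$, and finitely many rules of the form
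\[
 Y(p\oplus\delta_0)\ \leftarrow\ X_1(p\oplus\delta_1),\ X_2(p\oplus\delta_2),\ p_j=\beta .
\]
Here $\delta_0,\delta_1,\delta_2\in\{0,1\}^m$, the index $j$ and the bit $\beta$ are constants. The atom on the left is the \emph{head}, the atoms on the right are the \emph{premises}, and $p_j=\beta$ is the \emph{test}. Any of the premises and the test may be absent.

A \emph{fact} is a predicate applied to a particular string. Let $I_0=\emptyset$. Let $I_{t+1}$ consist of the heads of all rules, evaluated at all $p$ that pass the test and for which the premises lie in $I_t$. Then $I_t\subseteq I_{t+1}$. A fact is \emph{derivable} if it lies in some $I_t$. The program \emph{accepts} if some fact $\Goal(p)$ is derivable.
\end{definition}

\begin{example}\label{ex:increment}
The inference of $Y(p+1)$ from $X(p)$, for all $p<2^m-1$, takes $2m$ rules. Put $H_0=X$, take fresh predicates $H_1,\dots,H_m$, and for $0\le j<m$ include
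\[
 H_{j+1}(p\oplus e_j)\leftarrow H_j(p),\ p_j=1
 \qquad\text{and}\qquad
 Y(p\oplus e_j)\leftarrow H_j(p),\ p_j=0 .
\]
\end{example}

\subsection{Words and Routes}

It is easier to program with words than with single facts. An \emph{array program} has finitely many arrays indexed by $\{0,1\}^m$, whose entries are words of a fixed length. It has finitely many assignments
\[
 Y[p]\ \leftarrow\ \varphi(p,X_1[p'],X_2[p''])
\]
with at most two premises. Each of $p'$ and $p''$ is either $p\oplus\delta$ for a constant $\delta$, or $p-1$, in which case $p>0$ is required. The partial function $\varphi$ is given by a Boolean circuit with an extra output that says whether $\varphi$ is defined.

A table that gives values to some array entries is the \emph{outcome} of the program if it satisfies two conditions.
\begin{itemize}
\item Whenever the premises of an assignment have values in the table and $\varphi$ is defined on them, the table gives the resulting value to the left side.
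\item Every value in the table is produced by a finite sequence of assignments that starts from the empty table.
\end{itemize}

\begin{lemma}[Word Lemma]\label{lem:word}
An array program that has an outcome can be converted in polynomial time into a Horn program of width $m$ with predicates $X^{i,\beta}$, such that $X^{i,\beta}(p)$ is derivable if and only if the outcome gives $X[p]$ a value whose $i$th bit is $\beta$.
\end{lemma}

\begin{proof}
We treat each assignment separately. For every input and gate $g$ of its circuit, take fresh predicates $g^0$ and $g^1$. An input that is a bit of $p$ is supplied by rules with a test and no premise. An input that is a bit of an array entry is copied from the predicates of that array, by a shift $\delta$ or by Example~\ref{ex:increment}. A gate $g=g_1\circ g_2$ gets the four rules $g^{\alpha\circ\beta}(p)\leftarrow g_1^\alpha(p),g_2^\beta(p)$.

With a constant number of further rules, derive $\mathrm{Ready}(p)$ when the first bit of every premise has arrived, with either value, and the extra output is $1$. If $g$ is the $i$th output of the circuit, add the rules $Y^{i,\beta}(p)\leftarrow g^\beta(p),\mathrm{Ready}(p)$.

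By induction on derivations, every derived array fact agrees with the outcome. Indeed, $\mathrm{Ready}(p)$ implies that the premises have values in the outcome, and the derived gate values are then those of the circuit on these values. Conversely, every value in the outcome is derived, by induction on the sequence of assignments that produces it.
\end{proof}

A rule cannot jump from an index to an address stored at that index. Instead, we will walk there one bit at a time, and different walks must not collide.

Let $d_0,d_1,\dots,d_{\tau-1}$ be distinct strings in $\{0,1\}^m$. For $0\le j\le m$, let $P_j(t)$ consist of the $j$ leading bits of $d_t$, followed by the number of $t'<t$ for which $d_{t'}$ has the same $j$ leading bits. By distinctness, this number fits into $m-j$ bits. Each $P_j$ is injective, $P_0(t)=t$, and $P_m(t)=d_t$.

For $0\le j<m$ and $0\le h\le m$, let $P_{j,h}(t)$ take its $h$ lowest bits from $P_{j+1}(t)$ and its other bits from $P_j(t)$. Let $\beta_j(t)$ be the bit of $d_t$ that follows the $j$ leading bits.

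\begin{lemma}[Routing Lemma]\label{lem:route}
For all $j$ and $h$, the map $t\mapsto(\beta_j(t),P_{j,h}(t))$ is injective.
\end{lemma}

\begin{proof}
Suppose that $t<t'$ have the same image. Since $P_{j,h}(t)$ begins with the $j$ leading bits of $d_t$, the strings $d_t$ and $d_{t'}$ share $j+1$ leading bits. Counting the indices in $[t,t')$ that have these $j+1$ leading bits, and those that have the first $j$ of them, gives
\[
 0<P_{j+1}(t')-P_{j+1}(t)\le P_j(t')-P_j(t).
\]
The right side is less than $2^h$, because $P_j(t)$ and $P_j(t')$ agree outside their $h$ lowest bits. Hence $P_{j+1}(t)$ and $P_{j+1}(t')$ differ modulo $2^h$, a contradiction.
\end{proof}

\subsection{Simulating RAMs Using Horn Programs}

\begin{theorem}[Simulation Theorem]\label{thm:simulation}
Let a RAM program and an input of total length $q$ be given, together with integers $w$, $T$ and $m$ such that $2^{m-1}>(2w+4)T$. In $\poly(q+w+m)$ time we can construct a Horn program of width $m$ that accepts if and only if the RAM, with word length $w$, accepts the input within $T$ steps.
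\end{theorem}

\begin{proof}
We first replace the RAM by a process with states $\sigma_0,\dots,\sigma_\tau$ of $\poly(q+w+m)$ bits, which may request one earlier state at each tick. A state contains the input, the registers, the program counter, the numbers of elapsed steps and ticks, and scratch space. The process halts when the RAM halts or has made $T$ steps. A designated bit of the state is $1$ exactly when the RAM has accepted.

The memory is a binary trie of depth $w$, in which a missing subtree represents zeros. A node created at tick $t$ is kept in a designated field of $\sigma_t$, and $t$ serves as a pointer to it. The current state holds a pointer to the root. To read or write a word, the process requests the existing nodes on the path to that word and copies them into its scratch space. It then creates a new version of the whole path, from the leaf upwards. The requested nodes are no longer in the trie, so no state is requested twice. A RAM step takes at most $2w+4$ ticks, and hence $\tau<2^{m-1}$.

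For $t<\tau$, let $d_t\le t$ be the index requested at tick $t$. If there is no request, let $d_t=2^{m-1}+t$, and let $\sigma_d$ be the zero word for all $d\ge2^{m-1}$. The $d_t$ are distinct. There are circuits, constructible in polynomial time, that compute $d_t$ from $\sigma_t$, and $\sigma_{t+1}$ from $\sigma_t$ and $\sigma_{d_t}$.

We next define a table. Put $S[p]=\sigma_p$ for $p\le\tau$ and for $p\ge2^{m-1}$. For each $t<\tau$, omitting the argument $t$ from $P_j$, $P_{j,h}$ and $\beta_j$, put
\begin{align*}
 Q_j[P_j]&=(d_t,P_0,\dots,P_j) &&(0\le j\le m),\\
 N_j[P_j]&=(n_0,n_1) &&(0\le j<m),\\
 B_{j,h,\beta_j}[P_{j,h}]&=(d_t,P_0,\dots,P_{j+1}) &&(0\le j<m,\ 0\le h\le m),\\
 B'_{j,h,\beta_j}[P_{j,h}]&=(d_t,P_0,\dots,P_m,\sigma_{d_t}) &&(0\le j<m,\ 0\le h\le m).
\end{align*}
Here $n_\beta$ counts the $t'\le t$ such that $d_{t'}$ has the same $j$ leading bits as $d_t$ and $\beta_j(t')=\beta$. All other entries have no value. By Lemma~\ref{lem:route} and the injectivity of $P_j$, no entry is specified twice.

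The \emph{route} of $t$ is the sequence of slots $(j,h,\beta_j,P_{j,h})$ in lexicographic order of $(j,h)$. Its indices lead from $t$ to $d_t$, changing at most one bit at a time. Consider the following assignments.
\begin{enumerate}
\item Set $S[p]$ for $p=0$ and for $p\ge2^{m-1}$, without premises.
\item Compute $Q_0[p]$ from $S[p]$, if $p<2^{m-1}$ and this state is not halting.
\item Compute $N_j[p]$ from $Q_j[p]$ if the $m-j$ lowest bits of $p$ are zero. Otherwise compute it from $Q_j[p]$ and $N_j[p-1]$.
\item Compute $B_{j,0,\beta}[p]$ from $Q_j[p]$ and $N_j[p]$, if $\beta=\beta_j$.
\item Copy $B_{j,h,\beta}[p]$ or $B_{j,h,\beta}[p\oplus e_h]$ to $B_{j,h+1,\beta}[p]$, if the copied word satisfies $P_{j,h+1}=p$. Copy $B_{j,m,\beta}[p]$ to $Q_{j+1}[p]$.
\item Compute $B'_{m-1,m,\beta}[p]$ from $Q_m[p]$ and $S[p]$, if $\beta=\beta_{m-1}$.
\item Copy an entry of a $B'$ array to the preceding slot of its route. This uses one assignment for each pair of $B'$ arrays and each shift in $\{0,e_0,\dots,e_{m-1}\}$. The copied word determines the route, so a circuit can check whether the assignment applies.
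\item Compute $S[p]$ from $S[p-1]$ and $B'_{0,0,\beta}[p-1]$.
\end{enumerate}
Applied to values from the table, each assignment produces the value that the table prescribes. Moreover, every value is produced, by induction on $t$. Starting from $S[t]$, the assignments carry the request along its route, bring the answer back, and produce $S[t+1]$. The only other entries needed are $S[d_t]$ and entries $N_j[P_j-1]$ that belong to earlier requests, and these are already available.

The table is therefore the outcome of an array program of polynomial size. Apply Lemma~\ref{lem:word} and add the rule $\Goal(p)\leftarrow S^{i,1}(p)$, where $i$ is the position of the acceptance bit.
\end{proof}

\section{Packing a Register into Pebbles}\label{sec:pebbles}

Throughout this section, fix $k\ge2$ and $1\le c\le k-1$. Let a Horn program with $s\ge1$ rules and width $m=(k-c)\ell$ be given, where $2^\ell\ge k$. We construct two graphs with $O(s\ell2^\ell)$ vertices. With $k+1$ pebbles, Spoiler will be able to trace a derivation backwards. With $k+c$ pebbles, he will still be unable to win in fewer moves than the depth of a derivation.

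\subsection{Tokens and Masks}

Identify $\{0,1\}^\ell$ with the field of order $2^\ell$, and let $\mathcal C$ be a Reed--Solomon code of length $k$ and dimension $k-c$ over this field. For $p\in\{0,1\}^m$, let $\bar p=(\bar p_1,\dots,\bar p_k)$ be the unique codeword whose first $k-c$ symbols form $p$. The map $p\mapsto\bar p$ is $\F$-linear, and distinct codewords differ in more than $c$ symbols.

\begin{definition}
A \emph{token} is a pair $u=(i,a)$ with $1\le i\le k$ and $a\in\{0,1\}^\ell$. We call $i$ its \emph{row} and $a$ its \emph{symbol}. The \emph{tokens of $p$} are $(1,\bar p_1),\dots,(k,\bar p_k)$. For $\delta\in\{0,1\}^m$, the \emph{shift} $u\oplus\delta$ is the token $(i,a\oplus\bar\delta_i)$.

A set of tokens \emph{spells} $p$ if, for every row $i$, the symbol $\bar p_i$ is the sum of an odd number of symbols of tokens from that row of the set.
\end{definition}

If a set spells $p$, then its shift by $\delta$ spells $p\oplus\delta$.

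\begin{definition}
A \emph{mask} is a function $f$ from tokens to $\F$ that is affine on each row, and for which $\sum_{i=1}^k f(i,\bar p_i)$ does not depend on $p$. This sum is the \emph{charge} of $f$.
\end{definition}

The masks form a vector space, and the charge is a linear function on it. If $f$ is a mask, then $u\mapsto f(u\oplus\delta)$ is a mask of the same charge. The indicator function $\iota$ of the first row is a mask of charge $1$.

Fix a basis $g_1,\dots,g_r$ of the masks of charge $0$. We have $1\le r\le k(\ell+1)$, and such a basis can be found by Gaussian elimination. Extend it periodically by $g_{j+r}=g_j$.

\begin{lemma}[Token Lemma]\label{lem:token}
A set of at most $k+c$ tokens spells at most one string. If it spells none, then some mask of charge $1$ vanishes on it.
\end{lemma}

\begin{proof}
A set that spells a string meets every row, so it has more than one token in at most $c$ rows. The codewords of any two strings that it spells agree in all other rows, and are therefore equal.

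For the second claim, associate with $u=(i,a)$ the vector $\hat u\in\F^k\times(\F^\ell)^k$ whose first part is the $i$th unit vector, and whose second part has $a$ in position $i$ and zeros elsewhere. Let $V$ be the span of these vectors for the given set, and let $\mathbf 1\in\F^k$ be the all-ones vector. The set spells $p$ if and only if $(\mathbf 1,\bar p)\in V$. If it spells nothing, then
\[
 (\mathbf 1,0)\notin V+(\{0\}\times\mathcal C).
\]
Choose a linear functional $\phi$ that vanishes on the right side and has $\phi(\mathbf 1,0)=1$. The function $f(u)=\phi(\hat u)$ is affine on each row and vanishes on the set. For every $p$, it satisfies $\sum_i f(i,\bar p_i)=\phi(\mathbf 1,\bar p)=1$.
\end{proof}

\subsection{The Graphs}

Add to the program a \emph{final rule}, which has the single premise $\Goal(p)$, no test and no head. It has no effect on the sets $I_t$. Discard any predicate that occurs in no rule.

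Each rule $R$ has a set $D_R$ of allowed tokens. If $R$ has no test, all tokens are allowed. If it has the test $p_j=\beta$, then $p_j$ is a particular bit of a particular symbol $\bar p_i$, and we exclude the tokens of row $i$ in which this bit differs from $\beta$. If $p$ passes the test, then its tokens lie in $D_R$. Conversely, since an odd number of copies of $\beta$ sum to $\beta$,
\begin{equation}\label{eq:test}
 \text{every string spelled by a subset of $D_R$ passes the test of $R$.}
\end{equation}

A rule has one \emph{wire} for its head and two \emph{twin} wires for each premise. Thus every wire $\omega$ belongs to a rule and to an atom $X_\omega(p\oplus\delta_\omega)$ of that rule. Put $L=2kr$. We use the following variables over $\F$:
\begin{itemize}
\item $x_X(u)$ for every predicate $X$ and every token $u$;
\item $y_{\omega,j}(u)$ for every wire $\omega$ of a rule $R$, every $1\le j\le L$, and every $u\in D_R$;
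\item $\lambda_{\omega,j}$ for every wire $\omega$ and every $1\le j\le L$.
\end{itemize}
The families $x_X$ and $y_{\omega,j}$ are called \emph{layers}. We write $y_{\omega,0}(u)$ for the variable $x_{X_\omega}(u\oplus\delta_\omega)$.

For $b\in\{0,1\}$, the system $E_b$ has the following equations for every rule $R$ and every $u\in D_R$:
\begin{align}
 y_{\omega,j-1}(u)+y_{\omega,j}(u)+g_j(u)\,\lambda_{\omega,j}&=0
   \qquad(\omega\text{ a wire of }R,\ 1\le j\le L),\label{eq:wire}\\
 \sum_{\omega\text{ a wire of }R}y_{\omega,L}(u)&=
   \begin{cases} b\,\iota(u)&\text{if $R$ is the final rule,}\\ 0&\text{otherwise.}\end{cases}\label{eq:rule}
\end{align}

We turn $E_b$ into a coloured graph $G_b$ in the manner of~\cite{CFI92}. Call the variables and equations \emph{objects}, identifying corresponding equations of the two systems. Each object has its own colour. A variable $z$ contributes two vertices $(z,0)$ and $(z,1)$. An equation $e$ contributes a vertex $(e,\alpha)$ for each satisfying assignment $\alpha$ to the variables occurring in it. This vertex is adjacent to $(z,\alpha(z))$ for each such variable $z$.

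Every equation has between one and five variables. Hence $G_0$ and $G_1$ have equally many vertices of each colour, and they have $O(s\ell2^\ell)$ vertices and edges.

A pebble pair that respects colours lies on one object. The difference between its two values, or its two assignments, gives an \emph{offset} to that variable, or to each variable of that equation. The offsets on an equation satisfy the version of that equation in $E_1$. A pair on a variable and a pair on an equation containing it respect adjacency if and only if they give that variable the same offset.

\subsection{Spoiler Follows a Derivation}

\begin{lemma}\label{lem:spoiler}
If the program accepts, then Spoiler wins the $(k+1)$-pebble game on $G_0$ and $G_1$.
\end{lemma}

\begin{proof}
We may assume that Duplicator respects colours and adjacency for as long as she can. With one spare pair, Spoiler can move from a variable to an equation containing it, or in the other direction, while retaining the offset of that variable. He places the spare pair first and then frees the old pair.

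Say that a layer is \emph{odd at $p$} if its $k$ variables at the tokens of $p$ currently have offsets, and these sum to $1$. Suppose that $p$ passes the test of the rule of $\omega$, and that $k$ pairs lie on the equations~\eqref{eq:wire} for $\omega$, $j$ and the tokens of $p$. Those equations that contain $\lambda_{\omega,j}$ must give it the same offset, or else Spoiler wins by pebbling that variable. Since $g_j$ has charge $0$, summing the equations shows that $y_{\omega,j-1}$ is odd at $p$ if and only if $y_{\omega,j}$ is. Spoiler can therefore carry an odd layer from either end of the wire to the other. Note that $y_{\omega,0}$ is odd at $p$ exactly when $x_{X_\omega}$ is odd at $p\oplus\delta_\omega$.

We show by induction on $t$ that if $Y(p')\in I_t$ and $x_Y$ is odd at $p'$, then Spoiler wins. Choose a rule and a string $p$ that derive $Y(p')$ from premises in $I_{t-1}$. Spoiler carries the odd layer along the head wire and moves onto the $k$ equations~\eqref{eq:rule} for the tokens of $p$. Their sum shows that the last layer of some premise wire is odd at $p$. In particular, if there are no premises, Duplicator has already lost. Otherwise Spoiler carries this layer to the predicate of that premise, and the induction hypothesis applies.

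To begin the game, Spoiler chooses a derivable fact $\Goal(p)$ and pebbles the equations~\eqref{eq:rule} of the final rule for the tokens of $p$. Since $\iota$ has charge $1$, one of the two wires is odd at $p$. He carries this layer to $x_{\Goal}$ and wins by the claim.
\end{proof}

\subsection{Duplicator Prevents Shortcuts}

We describe Duplicator's strategy on an auxiliary graph $\Gamma$. The predicates and rules are vertices of $\Gamma$, called \emph{hubs}. Each wire is a path of $2k$ edges from its predicate to its rule, with its own inner vertices.

Every object has a \emph{site}, which is a vertex or an edge of $\Gamma$.
\begin{itemize}
\item The layer $x_X$ has site $X$, and the equations~\eqref{eq:rule} have site $R$.
\item For $1\le h\le2k$, the layer $y_{\omega,hr}$ is sited at the vertex reached after $h$ edges of $\omega$.
\item The $h$th edge of $\omega$ is the site of $\lambda_{\omega,j}$ and of the equations~\eqref{eq:wire} for $(h-1)r<j\le hr$. It is also the site of $y_{\omega,j}$ for $(h-1)r<j<hr$.
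\end{itemize}
An equation involves only variables at its own site or at the endpoints of that site.

Suppose that at most $k+c$ pairs lie on objects. Take the subgraph of $\Gamma$ formed by their sites and the endpoints of these sites, and call its connected components \emph{clusters}. Since $k+c<2k$, a cluster contains no entire wire. It is therefore a tree with at most one hub. The \emph{wires of a cluster} are all wires at its hub if it has one, and otherwise the single wire in which it lies.

\begin{definition}
A \emph{local solution} of a cluster assigns a mask to every layer sited in the cluster and a bit to every variable $\lambda_{\omega,j}$ sited in it. The equations~\eqref{eq:wire} and~\eqref{eq:rule} sited in the cluster must hold with $b=1$ for all tokens, including those outside $D_R$.

A \emph{pattern} of a cluster assigns a bit to each of its wires. If the cluster contains a predicate, all bits must be equal. If it contains a rule, their sum must be $1$ for the final rule and $0$ for any other rule.
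\end{definition}

In a local solution, all layers along one wire have the same charge, because every $g_j$ has charge $0$. These charges form a pattern.

Every object other than a variable $\lambda_{\omega,j}$ is indexed by a token. The \emph{token set} of a cluster consists of the tokens of its pebbled objects, with one adjustment. If the cluster contains a predicate, a token $u$ of an object on the wire $\omega$ is entered as $u\oplus\delta_\omega$, so that all tokens are expressed in the coordinates of the predicate.

A cluster is \emph{locked} if its token set spells a string $p$. By Lemma~\ref{lem:token}, this string is unique. A locked cluster has at least $k$ pebble pairs, so at most one cluster is locked. It associates a fact with each of its wires $\omega$. This fact is $X(p)$ if the cluster contains the predicate $X$, and it is $X_\omega(p\oplus\delta_\omega)$ otherwise.

These notions behave well when a pair is added. Suppose that a cluster $K'$ becomes part of a cluster $K$. The token set of $K'$ is then contained in that of $K$, after a shift by $\delta_\omega$ if $K'$ lies within a wire $\omega$ and only $K$ contains its predicate. Consequently,
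\begin{equation}\label{eq:lock}
 \text{if $K'$ is locked, so is $K$, with the same facts on the wires of $K'$.}
\end{equation}

The next lemma says that the pebbles of an unlocked cluster place no constraint on its pattern.

\begin{lemma}[Retuning Lemma]\label{lem:retune}
Let an unlocked cluster have a local solution, and let $\pi$ be any pattern of the cluster. There is a local solution with pattern $\pi$ that agrees with the given one on every variable that is pebbled or occurs in a pebbled equation.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:token}, some mask $f$ of charge $1$ vanishes on the token set. We leave all variables $\lambda_{\omega,j}$ unchanged.

Suppose that the cluster contains a predicate $X$ and that the pattern has to change. Add $f$ to $x_X$, and add $u\mapsto f(u\oplus\delta_\omega)$ to the layers of the cluster on each wire $\omega$. If the cluster contains no predicate, add $f$ to its layers on each wire whose bit has to change. When the cluster contains a rule, there is an even number of such wires, so~\eqref{eq:rule} is preserved.

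In both cases the equations~\eqref{eq:wire} are preserved and the new pattern is $\pi$. No value at the token of a pebbled object has changed.
\end{proof}

\begin{lemma}\label{lem:duplicator}
If $I_{t_0}$ contains no fact $\Goal(p)$, then Duplicator survives $t_0$ moves of the bijective $(k+c)$-pebble game on $G_0$ and $G_1$.
\end{lemma}

\begin{proof}
Call a pattern of a locked cluster \emph{$t$-safe} if the fact of every wire with bit $1$ lies outside $I_t$. A $t$-safe pattern is also $(t-1)$-safe. With $t$ moves remaining, Duplicator maintains the following invariant.
\begin{quote}
Every cluster has a local solution, and the offsets of all pebble pairs are given by these solutions. If a cluster is locked, the pattern of its solution is $t$-safe.
\end{quote}
All offsets then come from a single assignment, so the position is a partial isomorphism. The invariant holds initially. When Spoiler picks up a pair, Duplicator restricts the solutions to the remaining clusters, and~\eqref{eq:lock} shows that the invariant persists.

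Now let $t\ge1$, and let $o$ be any object. We construct local solutions for the position with an additional pair on $o$. They will preserve all existing offsets and satisfy the invariant for $t-1$. Let $K$ be the cluster that would contain $o$. The other clusters keep their solutions.

\medskip\noindent\emph{Choosing a pattern.}
We choose a pattern $\pi$ of $K$ that is $(t-1)$-safe if $K$ is locked, and that extends the pattern of any old locked cluster contained in $K$.

Suppose first that $K$ contains no old locked cluster. Give every wire the bit $0$, except that if $K$ contains the final rule, one of its two wires gets the bit $1$. If $K$ is locked, the fact of that wire has the form $\Goal(p)$, and so it lies outside $I_{t_0}$.

Suppose next that $K$ contains an old locked cluster $K'$. If $K$ has no hub beyond any hub of $K'$, keep the old pattern, which is safe by~\eqref{eq:lock}. Otherwise $K'$ lies within one wire $\omega$, with some bit $\beta$, and $K$ contains a hub at one end of $\omega$. Keep the bit $\beta$ on $\omega$ and proceed as follows.
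\begin{itemize}
\item If the hub is a predicate, give all its wires the bit $\beta$. They all have the same fact.
\item If the hub is a rule and $\omega$ is a premise wire, give the twin of $\omega$ the bit $\beta$, or the bit $1-\beta$ in the case of the final rule. Give all other wires the bit $0$. Twins have the same fact, and the facts of the final rule lie outside $I_{t_0}$.
\item If the hub is a rule and $\omega$ is its head wire with $\beta=0$, give all wires the bit $0$.
\item If the hub is a rule $R$ and $\omega$ is its head wire with $\beta=1$, let $p$ be the string spelled by $K$. Since $K$ contains no predicate, its tokens lie in $D_R$. By~\eqref{eq:test}, $p$ passes the test of $R$. The head of $R$ at $p$ lies outside $I_t$, so $R$ has a premise that at $p$ lies outside $I_{t-1}$. Give one wire of that premise the bit $1$, and give the remaining premise wires the bit $0$.
\end{itemize}
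In every case, $\pi$ is a pattern with the required properties.

\medskip\noindent\emph{Realizing the pattern.}
The restriction of $\pi$ to an old cluster inside $K$ is a pattern of that cluster. An old locked cluster already has this pattern. We give it to every old unlocked cluster by Lemma~\ref{lem:retune}, without changing any offset.

At a vertex of $K$ that belongs to no old cluster, give each layer the mask $\iota$ or $0$, according to the corresponding bit of $\pi$. This satisfies~\eqref{eq:rule} if the vertex is a rule.

At most one edge of $K$ is new, namely the site of $o$. If there is such an edge, the layers of its wire at its two ends now have the same charge. Their difference is therefore a linear combination of $g_1,\dots,g_r$. Use the coefficients as the values of the $r$ variables $\lambda_{\omega,j}$ on this edge, and define the intermediate layers by~\eqref{eq:wire}. This completes a local solution of $K$ with pattern $\pi$.

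\medskip\noindent\emph{The bijection.}
For each object $o$, the solutions constructed for $o$ give offsets to the variable $o$, or to the variables of the equation $o$. In the latter case they satisfy that equation in $E_1$. Adding these offsets is a bijection from the colour class of $o$ in $G_0$ to its colour class in $G_1$. Duplicator announces the union of these bijections. When Spoiler chooses a vertex of colour $o$, she adopts the solutions constructed for $o$, and the invariant holds for $t-1$.
\end{proof}

\subsection{The Compression Theorem}

It remains to remove the colours.

\begin{theorem}[Compression Theorem]\label{thm:compression}
Fix $k\ge2$ and $1\le c\le k-1$. There is a constant $A$ with the following property. Given a Horn program with $s\ge1$ rules and width $(k-c)\ell$, where $2^\ell\ge k$, and given $n\ge As\ell2^\ell$, we can construct in $n\cdot\poly(\log n)$ time two simple uncoloured graphs with $n$ vertices and $O(n\log n)$ edges such that:
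\begin{enumerate}
\item if the program accepts, then a first-order sentence with $k+1$ variables distinguishes the graphs, and so does $k$-WL;
\item if $I_t$ contains no fact $\Goal(p)$, then $(k+c-1)$-WL does not distinguish the graphs within $t-k-c$ rounds.
\end{enumerate}
In particular, if the program does not accept, then the graphs are $(k+c-1)$-WL equivalent.
\end{theorem}

\begin{proof}
Construct $G_0$ and $G_1$. The field of order $2^\ell$ can be found by exhaustive search within the time bound. Assign to the colours distinct strings of length $B=O(\log n)$, each containing at least two ones.

To each graph add a path $z_1,\dots,z_B$ and a vertex $z_0$ adjacent to the whole path. Attach two leaves to $z_0$ and one leaf to $z_1$. Join every old vertex to those $z_j$ for which the string of its colour has a one in position $j$. Forget the colours, and add isolated vertices to reach order $n$.

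The three attached leaves are the only vertices of degree one. The vertex $z_0$ is the only vertex with two leaf neighbours, and the path consists of its other neighbours. Among these, $z_1$ is the one with a leaf neighbour, and the rest can be defined successively along the path. Hence each old colour class is defined in both graphs by the same first-order formula with three variables.

If the program accepts, then Lemma~\ref{lem:spoiler} and Theorem~\ref{thm:games} give a sentence with $k+1\ge3$ variables that distinguishes the coloured graphs. Substitute the definitions of the colours into this sentence and restrict its quantifiers to the old vertices. The resulting sentence distinguishes the new graphs. By Theorem~\ref{thm:games}, so does $k$-WL.

For the second claim, Duplicator follows Lemma~\ref{lem:duplicator}, extends her bijections by the identity on the new vertices, and ignores pebbles placed there. Her bijections preserve the old colours, so they preserve adjacency to the new vertices. She therefore survives $t$ moves with $k+c$ pebbles, and Theorem~\ref{thm:games} applies.
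\end{proof}

\section{Superlinear Unconditional Lower Bounds}

\subsection{Time}

We combine the Simulation and Compression Theorems with a direct diagonalization.

\begin{theorem}\label{thm:time}
Fix integers $c\ge1$ and $k\ge c+2$. There is a constant $C$ for which the following holds. Suppose that a RAM accepts every pair of $(k+c-1)$-WL equivalent graphs, and rejects every pair that is distinguished by a first-order sentence with $k+1$ variables. Then for every sufficiently large $n$, it takes more than
\[
 n^{k-c}/(\log n)^C
\]
steps on some pair of graphs with $n$ vertices and $O(n\log n)$ edges.
\end{theorem}

\begin{proof}
Put $\kappa=k-c\ge2$, and let $\mathcal A$ be such a RAM. We define a RAM program $M$, which is run with word length $q^2$ on inputs of length $q$. It interprets its input $y$ as the code of a program $M'$, followed by an integer $n$ in binary and some padding. It then performs three steps.
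\begin{enumerate}
\item Let $m$ be the least multiple of $\kappa$ with $2^{m-1}>(2q^2+4)2^q$. By Theorem~\ref{thm:simulation}, construct a Horn program of width $m$ that accepts if and only if $M'$, with word length $q^2$, accepts $y$ within $2^q$ steps.
\item Apply Theorem~\ref{thm:compression} with $\ell=m/\kappa$ to obtain two graphs of order $n$. Reject if $n$ is too small for this.
\item Simulate $\mathcal A$ on these graphs and return its answer.
\end{enumerate}

The Horn program has $\poly(q)$ rules, and $2^\ell\le2^{q/\kappa}\poly(q)$. Thus there is a constant $a$, independent of $\mathcal A$, such that for large $q$ the second step succeeds whenever $n\ge q^a2^{q/\kappa}$.

Given a large $n$, let $q$ be the largest integer satisfying this inequality. Then $n=O(q^a2^{q/\kappa})$ and $q=\Theta(\log n)$. Also $\log n\le q/2+O(\log q)$, so there is a string $y$ of length $q$ that encodes the program $M'=M$ and this integer $n$. We consider the run of $M$ on $y$.

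The first two steps take $2^{q/2}\poly(q)$ time. The words of $\mathcal A$ have $O(q)$ bits. Each of its instructions can therefore be simulated in $O(q^{a'})$ steps, where $a'$ depends only on the instruction set. Put $C=a\kappa+a'+1$.

Suppose that $\mathcal A$ takes at most $n^\kappa/(\log n)^C$ steps on the constructed pair. Then the third step takes $O(2^q/q)$ time, and for large $n$ the program $M$ halts on $y$ within $2^q$ steps. By Theorem~\ref{thm:compression}, $\mathcal A$ accepts the pair if and only if the Horn program does not accept. Hence $M$ accepts $y$ if and only if $M$ does not accept $y$, a contradiction.
\end{proof}

\begin{corollary}\label{cor:time}
For every fixed $k\ge3$, each of the following problems requires $n^{k-1}/(\log n)^{O(1)}$ time on a deterministic word RAM, for graphs with $n$ vertices and $O(n\log n)$ edges:
\begin{enumerate}
\item deciding $k$-WL equivalence;
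\item deciding equivalence in $(k+1)$-variable first-order logic, with or without counting quantifiers;
\item deciding whether two graphs receive equally many homomorphisms from every graph of treewidth at most $k$.
\end{enumerate}
\end{corollary}

\begin{proof}
Apply Theorem~\ref{thm:time} with $c=1$. By Theorem~\ref{thm:games}, both $k$-WL equivalence and equivalence without counting meet its requirements. The other two relations coincide with $k$-WL equivalence~\cite{CFI92,Dvo10,DGR18}.
\end{proof}

\subsection{Rounds}

For the iteration number, we apply the Compression Theorem to a binary counter.

\begin{theorem}\label{thm:rounds}
Fix $k\ge2$ and $1\le c\le k-1$. For every sufficiently large $n$, there are two $n$-vertex graphs that $k$-WL distinguishes, but for which $(k+c-1)$-WL needs
\[
 \Omega\bigl((n/\log^2 n)^{k-c}\bigr)
\]
rounds to do so. In particular, the maximum iteration number of $k$-WL on $n$-vertex graphs is $\Omega(n^{k-1}/(\log n)^{2k-2})$.
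\end{theorem}

\begin{proof}
Let $m=(k-c)\ell$. We use a Horn program with three parts. A chain of $m$ rules, each testing one bit, derives $X(0)$. Example~\ref{ex:increment} derives $X(p+1)$ from $X(p)$. A second chain of $m$ tests derives $\Goal(2^m-1)$ from $X(2^m-1)$.

This program has $O(\ell)$ rules and accepts. By induction, $X(p)\notin I_p$, so $I_{2^m-1}$ contains no fact of $\Goal$. Choose the largest $\ell$ for which Theorem~\ref{thm:compression} permits order $n$. Then $2^\ell=\Theta(n/\log^2n)$, and the graphs are not distinguished within $2^m-1-k-c$ rounds. This proves the first claim.

Now take $c=1$. Suppose that round $\rho+1$ does not refine the partition of the first graph, and that the graphs are not distinguished after this round. Each colour of round $\rho$ then splits into just one colour in the first graph. The same colours occur in the second graph, so the joint partition of the tuples of both graphs is stable. The graphs would never be distinguished, which is false. The iteration number of the first graph is therefore at least $2^m-O(1)$.
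\end{proof}

\begin{corollary}
For every fixed $k\ge2$, the maximum iteration number of $k$-WL on $n$-vertex graphs is $n^{k-1\pm o(1)}$.
\end{corollary}

\begin{proof}
Combine Theorem~\ref{thm:rounds} with the upper bound $O(n^{k-1}\log n)$ of Grohe, Lichter and Neuen~\cite{GLN23}, which for $k=2$ is due to Lichter, Ponomarenko and Schweitzer~\cite{LPS19}.
\end{proof}

\begin{remark}\label{rem:limit}
The exponent $k-1$ is a natural limit for our proof of the time bound. One round of $k$-WL takes polylogarithmic parallel time with polynomially many processors, so equivalence can be decided in parallel time $n^{k-1+o(1)}$. Suppose that a near-linear time reduction packed $T$ arbitrary RAM steps into graphs of order $T^{1/(k-1+\varepsilon)}$. It would then give every long sequential computation a parallel simulation in time $T^{1-\Omega(1)}$ with $\poly(T)$ processors.
\end{remark}

\section{Conclusion}

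We have shown that Weisfeiler--Leman equivalence in dimension $k\ge3$ needs $n^{k-1-o(1)}$ time on random access machines, with no complexity assumption and no restriction on space. We have also determined the worst-case number of refinement rounds up to logarithmic factors. Both results come from the Compression Theorem, in which a code lets $k$ pebbles carry a register of nearly $(k-1)\log n$ bits and prevents a spare pebble from altering it.

Three questions remain open.

\begin{question}
Where between $k-1$ and $k+1$ is the optimal exponent for deciding $k$-WL equivalence? In particular, is there a superlinear lower bound for $k=2$? Remark~\ref{rem:limit} suggests that a larger lower bound needs a different method.
\end{question}

\begin{question}
Can the logarithmic factors in the iteration number be removed? Our construction loses one logarithm in the number of vertices for the rules of the counter, and another for the length of the wires.
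\end{question}

\begin{question}
Is there an unconditional superlinear lower bound for log-CircuitSAT? That problem can be solved in polynomial time and nearly linear space. Our reduction instead relies on a fixed point with many more entries than the input has bits.
\end{question}

\end{document}
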